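\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\title[Framed mapping class groups]
{Finiteness properties of framed mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 57K20, 20F65, 30F30, 30F60}

\begin{abstract}
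Let $\phi$ be a framing of a punctured surface of genus $g\geq 2$.
We show that the stabilizer of $\phi$ in the mapping class group is of type
$F_{2g-3}$. In particular, it is finitely presented for $g\geq 3$.
If $\phi$ is of holomorphic type, then the rational homology of the stabilizer
in degree $2g-2$ is infinite dimensional, so the bound is optimal in every
genus and for every holomorphic signature.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g$ and let $P\subset S$ be a
non-empty finite set. A \emph{framing} of $S-P$ is a homotopy class $\phi$ of
nowhere vanishing vector fields on $S-P$. The \emph{order} $k_p$ of a point
$p\in P$ is the negative of the index of $\phi$ at $p$, so that
$\sum_pk_p=2g-2$. Points of positive order are \emph{zeros}, and points of
negative order are \emph{poles}. A framing without poles is of
\emph{holomorphic type}. The \emph{framed mapping class group}
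$\Mod(S,P)[\phi]$ is the stabilizer of $\phi$ in the pure mapping class group
$\Mod(S,P)$.

The horizontal direction of an abelian differential is a framing of the
complement of its zeros. Calderon and Salter \cite{CS23} proved that for
$g\geq 5$, the monodromy group of a non-hyperelliptic component of a stratum is
the stabilizer of this framing. Framings are the integral analogs of
$\Z/r\Z$-spin structures, but for $g\geq 2$ their stabilizers have infinite
index. Thus these groups need not inherit any finiteness property from the
mapping class group. We use the following standard scale.

\begin{defi}
A group is \emph{of type $F_m$} if it has a classifying space with finite
$m$-skeleton. Its \emph{finiteness length} is the supremum of all such $m$.
\end{defi}

Type $F_1$ means finitely generated, and type $F_2$ means finitely presented.
Our first result is

\begin{theo}\label{main1}
Let $g\geq 2$ and let $\phi$ be a framing of $S-P$ with $\nu\geq 0$ poles.
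Then $\Mod(S,P)[\phi]$ is of type $F_{2g-3+\nu}$.
\end{theo}

Finite generation for $g\geq 5$ is due to Calderon and Salter \cite{CS23}.
For strata with sufficiently many simple zeros, Salter \cite{Sa25} identified
the framed mapping class group with the orbifold fundamental group of the
projectivized stratum, which gives finite presentability in these cases.
Randal-Williams \cite{RW14} computed the homology of framed mapping class groups
of surfaces with boundary in degrees at most $(g-4)/3$. We are not aware of an
earlier proof of finite presentability for a surface with one puncture in any
genus $g\geq 3$.

For framings of holomorphic type, Theorem \ref{main1} cannot be improved.

\begin{theo}\label{main2}
Let $g\geq 2$ and let $\phi$ be of holomorphic type. Then
\[\dim H_{2g-2}(\Mod(S,P)[\phi],\Q)=\infty.\]
Thus the finiteness length of $\Mod(S,P)[\phi]$ equals $2g-3$.
\end{theo}

Chen, Huang, Qiu and Yu (Theorem 1.2 of \cite{CHQY26}) recently obtained
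infinite dimensional homology in degree $2g-2$ when all zeros are simple and
$g\geq 7$. They work with configurations of $2g-2$ points on a fixed surface.
As in their work, we detect homology with lifts of the canonical linear system
to a cover of the symmetric product. Our cycles are different, since for a
single zero they have to come from a variation of the surface.

\begin{coro}
A framed mapping class group of genus $g\geq 2$ is finitely presented if and
only if $g\geq 3$ or the framing has a pole.
\end{coro}

All three statements also hold for compact surfaces with boundary and framings
up to homotopy relative to the boundary.

The proofs follow the scheme which Hamenst\"adt \cite{H20} used to generate spin
mapping class groups. One cuts the surface along curves with a prescribed spin
value, controls their stabilizers by twist linearity and point pushing, and
argues by induction over subsurfaces. We apply this scheme to curves of winding
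number zero, and to families of high dimension in place of edge paths.

In Section \ref{framings} we introduce pairs $(x,c)$ where $x$ is a point in
Teichm\"uller space and $c$ is a weighted multicurve of winding number zero.
A set of such pairs is called tame if, seen from $x$, both the multicurve and the
corrected framing $\phi+[c]$ are bounded. In Section \ref{delaunay} we construct
an equivariant map from Teichm\"uller space to a tame set. Its source is the
Delaunay decomposition of dilation surfaces, which goes back to Veech
(see \cite{DFG19,BCT25}). That moduli spaces of dilation surfaces classify framed
mapping class groups was shown in \cite{ABW23}.

In Section \ref{finite} we remove the weights from families of small dimension,
using the induction hypothesis for the pieces of the cut surface. To continue the
induction we spread the weights of peripheral curves over level sets of a harmonic
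function, where curves of non-zero winding number absorb them. This step is
inspired by the complex of cycles of \cite{BBM10} and by \cite{GW87}.

Theorem \ref{main2} is proved in Section \ref{infinite}. The appendix treats
points of order zero and surfaces with boundary.

\section{Framings and curves with vanishing winding number}\label{framings}

This section sets up the induction. In Sections \ref{framings}--\ref{finite}
the genus of $S$ is arbitrary and $\chi(S-P)<0$. Until the appendix we assume that
no point of $P$ has order zero. Let $Q\subset P$ be the set of points of order
$-1$, let $\nu$ be the number of all poles, and put
\[\mu=2g-2+\nu.\]

A subset of a space with an action of a group $H$ is \emph{$H$-bounded} if it is
contained in $HK$ for a compact set $K$. An \emph{$H$-complex} is a countable
locally finite polyhedron with a free simplicial action of $H$. Equivariant maps
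from an $H$-complex to a contractible $H$-space exist, and they are unique up to
equivariant homotopy. Continuous equivariant maps preserve boundedness.

\subsection{The affine space of framings}

We normalize framings to be radial and outward pointing near $Q$, and from now on
we take homotopies to be constant near $Q$. We fix such a refinement of $\phi$.
The refined framings form a torsor for $H^1(S,Q;\Z)=H_1(S-Q,\Z)$. Let $\A$ be the
associated real affine space. It is modeled on $V=H_1(S-Q,\R)$.

An oriented simple closed curve $\gamma\subset S-P$ has a winding number
$\psi(\gamma)$, which is an affine function of $\psi\in\A$. Up to sign, its linear
part is the intersection number with $\gamma$. We choose the direction of the Dehn
twist $T_\gamma$ so that twist linearity \cite{HJ89} reads
\begin{equation}\label{twist}
T_\gamma\psi=\psi+\psi(\gamma)[\gamma].
\end{equation}
The oriented boundary $\partial_q$ of a small disk about $q\in Q$ has winding
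number zero. Thus $\Mod(S,P)$ acts affinely on $\A$.

Let $F\subset S$ be a compact subsurface whose boundary curves, if any, have
winding number zero. The Poincar\'e--Hopf theorem gives
$\chi(F)=-\sum_{p\in F\cap P}k_p$. Hence
\begin{equation}\label{hopf}
\chi(F-P)\geq 0\quad\text{if $F$ contains no zero.}
\end{equation}
In particular, $\phi$ has a zero.

Pushing a point $z\in P-Q$ along a simple loop $\delta$ is a product
$T_{\delta'}T_{\delta''}^{-1}$, where $\delta',\delta''$ are homologous in $S-Q$
and their winding numbers differ by $\pm k_z$. As in Lemma 3.1 of \cite{H20},
formula (\ref{twist}) shows that this map acts on $\A$ by
\begin{equation}\label{push}
\psi\mapsto\psi\pm k_z[\delta].
\end{equation}

Let $\Gamma<\Mod(S,P)$ be the kernel of the action on $H_1(S,\Z/3\Z)$. It is
torsion free and acts freely on the Teichm\"uller space $\T$ of $(S,P)$.
Let $V_\partial\subset V$ be the span of the classes $[\partial_q]$. Define
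\[G=\{f\in\Gamma\mid f\phi-\phi\in V_\partial\}.\]
This is a subgroup of finite index of $\Mod(S,P)[\phi]$. The map
$\kappa(f)=f\phi-\phi$ is a homomorphism $G\to V_\partial$, and we put
$G^0=\ker\kappa$. Pushing a zero around the points of $Q$ shows that $\kappa(G)$ is
a lattice in $V_\partial$. We fix a continuous map
\[h:\T\to V_\partial\quad\text{with}\quad h(fx)=h(x)+\kappa(f)\quad(f\in G).\]

\subsection{Cutting along admissible multicurves}

A \emph{multicurve} is a set of distinct isotopy classes of disjoint essential
non-peripheral simple closed curves in $S-P$. It is \emph{admissible} if
$\phi(\gamma)=0$ for each of its curves. Separating curves are allowed.

Let $\sigma\neq\emptyset$ be admissible. Make $\phi$ transverse to $\sigma$, cut
along $\sigma$, and cap each new boundary circle with a disk containing one marked
point of order $-1$. We obtain framed surfaces $(S_v,P_v,\phi_v)$, the
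\emph{pieces} of $\sigma$. Objects belonging to a piece carry the index $v$.
By (\ref{hopf}), each piece contains a zero. Since $-\mu$ is the Euler
characteristic of the complement of the poles, we have
\begin{equation}\label{additive}
\mu=\sum_v\mu_v.
\end{equation}

Let $\A_\sigma\subset\A$ be the subspace on which the winding numbers of the curves
of $\sigma$ vanish. Framings of the pieces can be glued by inserting a fixed
rotationally symmetric vector field in an annulus about each curve of $\sigma$.
This defines an affine surjection $\prod_v\A_v\to\A_\sigma$, whose linear part is
induced by the inclusions. We choose the refinements $\phi_v$ so that they glue
to $\phi$. By the Mayer--Vietoris sequence, the kernel of the linear part lies in
$\bigoplus_vV_{\partial,v}$. Hence there are restriction maps
$\A_\sigma\to\A_v/V_{\partial,v}$. Let $\Gamma_\sigma$ be the stabilizer of
$\sigma$ in $\Gamma$.

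\begin{lemma}\label{orbits}
\begin{enumerate}
\item $\Gamma_\sigma$ fixes each oriented curve of $\sigma$. It maps onto a subgroup
of finite index of $\prod_v\Gamma_v$, and the kernel has finite index in the group
of multitwists about $\sigma$.
\item There are only finitely many $G$-orbits of admissible multicurves.
\end{enumerate}
\end{lemma}
\begin{proof}
An element of $\Gamma_\sigma$ fixes each vertex of the dual graph of $\sigma$,
because each piece contains a point of $P$. It acts trivially on the first homology
of this graph with coefficients in $\Z/3\Z$. So it can neither permute parallel
edges nor reverse a loop. The group $H_1(S_v,\Z/3\Z)$ is an invariant subquotient of
$H_1(S,\Z/3\Z)$, and hence the induced mapping class lies in $\Gamma_v$. The rest of
(1) holds since $\Gamma$ has finite index in $\Mod(S,P)$.

There are finitely many $\Gamma$-orbits of multicurves, so for (2) we may consider
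the admissible multicurves $f^{-1}\sigma$ with $\sigma$ fixed and admissible and
$f\in\Gamma$. Then $f\phi$ is an integral point of $\A_\sigma$, and its
$\Gamma_\sigma$-orbit determines the $G$-orbit of $f^{-1}\sigma$. By (\ref{push}),
pushing a zero inside each piece generates a cocompact group of translations of
$\A_\sigma$. Thus $\Gamma_\sigma$ has finitely many orbits of integral points.
\end{proof}

Let $E_\sigma\subset\T$ be the set of hyperbolic structures on $S-P$ for which all
curves of $\sigma$ have length one. For a piece, we take as $\T_v$ the Teichm\"uller
space with geodesic boundary of length one at the new marked points. It is a
contractible manifold with a free proper action of $\Gamma_v$, which is all we use.
By Fenchel--Nielsen coordinates, $E_\sigma$ is contractible, and the map
\[E_\sigma\to\prod_v\T_v,\qquad x\mapsto(x_v),\]
becomes a torus bundle after dividing by $\Gamma_\sigma$.

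\subsection{Tame sets}

A \emph{weight} is a formal real linear combination of oriented curves
\[c=\sum_{\gamma\in\sigma}c_\gamma\gamma+\sum_{q\in Q}c_q\partial_q,\]
where $\sigma$ is a multicurve and reversing an orientation changes the sign.
Its class in $V$ is $[c]$. Its \emph{support} $\supp c$ consists of those
$\gamma\in\sigma$ with $c_\gamma\neq 0$. Peripheral curves are never counted as
part of the support.

Let $\W$ be the set of pairs $(x,c)$ with $x\in\T$ and with $\supp c$ admissible or
empty. Fix a linear section $w\mapsto\tilde w$ of the map $\R^Q\to V_\partial$.
Then $G$ acts on $\W$ by
\[f(x,c)=(fx,f_*c+\widetilde{\kappa(f)}),\]
and $(x,c)\mapsto(x,\phi+[c])$ is equivariant. A map into $\W$ is
\emph{continuous} if $x$ is continuous and if, locally, $c$ is a combination of
finitely many fixed curves with continuous coefficients.

\begin{definition}
A subset of $\W$ is \emph{tame} if the points $(x,\phi+[c])$ form a
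$\Gamma$-bounded subset of $\T\times\A$ and the length of $\supp c$ at $x$ is
uniformly bounded.
\end{definition}

Replacing $\Gamma$ by $\Mod(S,P)$ gives the same notion.

\begin{lemma}\label{tame}
\begin{enumerate}
\item A set of pairs $(x,c)$ with empty support is tame if and only if $x$ ranges in
a $G$-bounded set and $[c]-h(x)$ is bounded.
\item A set of pairs $(x,c)$ with $x\in E_\sigma$ and $\supp c\subset\sigma$ is tame
if and only if each $x_v$ ranges in a $G_v$-bounded set and
$[c]-\sum_vh_v(x_v)$ is bounded in $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $x$ ranges in a $G$-bounded set, then so does $(x,\phi+h(x))$, by
equivariance. As $\Gamma$ acts trivially on $V_\partial$, the condition is
sufficient. Conversely, let $f^{-1}(x,\phi+[c])$ lie in a fixed compact set, with
$f\in\Gamma$. The integral points are discrete in $\A/V_\partial$, so $f$ lies in one
of finitely many cosets $Gf_i$. Hence $(x,\phi+[c])$ ranges in a $G$-bounded set.
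The $G$-invariant function $[c]-h(x)$ is bounded there.

(2) Only finitely many multicurves have bounded length on a compact subset of $\T$.
So tameness now means that the points $(x,\phi+[c])$ form a $\Gamma_\sigma$-bounded
subset of $E_\sigma\times\A_\sigma$.

Suppose that each $x_v$ ranges in a $G_v$-bounded set. The tuples
$(x_v,\phi_v+h_v(x_v))_v$ are then bounded for $\prod_v\Gamma_v$, and hence for the
image of $\Gamma_\sigma$. The multitwists in $\Gamma_\sigma$ act cocompactly on the
fibres of $E_\sigma$ and trivially on $\A_\sigma$. Therefore the points
$(x,\phi+\sum_vh_v(x_v))$ form a $\Gamma_\sigma$-bounded set. The vector
$[c]-\sum_vh_v(x_v)$ lies in the span of $\sigma$ and $V_\partial$, on which
$\Gamma_\sigma$ acts trivially. Under our supposition, tameness is thus equivalent
to boundedness of this vector.

Finally, the supposition holds for a tame set. Indeed, the points
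$(x_v,\phi_v)\in\T_v\times\A_v/V_{\partial,v}$ then form a $\Gamma_v$-bounded set,
and the coset argument from (1) applies.
\end{proof}

\section{Delaunay graphs of dilation surfaces}\label{delaunay}

Here we map all of Teichm\"uller space into a tame set. We need a version of Veech's
Delaunay decomposition which allows poles and large dilation cylinders. Results of
this kind can be found in \cite{DFG19,BCT25}. We include a proof of the precise
statement we use.

\subsection{Immersed disks}

Let $X$ be the Riemann surface given by $x\in\T$ and let $D=\sum_pk_pp$. A line bundle
of degree zero has a flat unitary connection. So there is a multivalued meromorphic
one-form on $X$ with divisor $D$ and with multipliers of modulus one. The winding
numbers of its horizontal direction differ from those of $\phi$ by a class in
$H^1(S,\R)$. Multiply the form by $\exp\int\eta$, where $\eta$ is the holomorphic
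one-form whose imaginary periods cancel this difference.

The result is a multivalued form $\omega$ with divisor $D$ and positive real
multipliers, whose horizontal direction is homotopic to $\phi$. Up to a constant
factor, it depends continuously and $G$-equivariantly on $x$. Its local primitives are
charts on $X-P$ whose transitions are \emph{homotheties} $z\mapsto az+b$ with $a>0$.
Near a point of $P$ the form is single valued. A zero is a cone point of angle
$2\pi(k_p+1)$, and a pole is at infinite distance.

A holomorphic map $f$ from a convex domain in $\C$ to $X-P$ is \emph{affine} if
$f^*\omega$ is a positive multiple of $dz$. We then call the domain \emph{immersed}.
Two affine maps which agree near a point agree on the intersection of their domains.
A boundary point $u$ of an immersed round disk is \emph{regular} if $f$ extends
affinely over $u$, and \emph{singular} if $f$ converges at $u$ to a zero. The
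boundary points close to a singular point are regular.

\begin{lemma}\label{disk}
If an immersed disk has a singular boundary point, then each of its boundary points
is regular or singular.
\end{lemma}
\begin{proof}
Let $f:B\to X-P$ be an immersed disk and let $u\in\partial B$ be neither regular nor
singular. We show that every other point $u'\in\partial B$ is regular. After rotating
$\omega$ we may assume that $u=0$ and that $B$ lies in the upper half-plane
$\mathbb H$.

The image of the radius ending at $0$ has no limit. Namely, a limit cannot be a pole,
and any other limit would make $0$ regular or singular. So this image accumulates at
some $y\in X-P$ and leaves a small neighborhood of $y$ infinitely often. Let $\iota$ be
an affine embedding of the unit disk $\mathbb D$ into this neighborhood with
$\iota(0)=y$. There are disjoint segments of the radius, shrinking to $0$, which
correspond to vertical chords of $\mathbb D$ whose distance from the center tends
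to zero.

Let $g_n$ be the homothety which maps the $n$-th chord to the $n$-th segment, and put
$B_n=g_n^{-1}B$. Then $fg_n=\iota$ on $B_n\cap\mathbb D$. The vertical diameter of $B_n$
contains the $n$-th chord, and its upper endpoint tends to infinity. Hence each point of
$\mathbb H$ lies in $B_n$ for all large $n$. Choose $n$ with $i/2\in B_n$ and
$g_n^{-1}u'\in\mathbb H$. Then choose $m$ so that $B_m$ contains both of these points.
The maps $fg_n$ and $fg_m$ agree near $i/2$ and hence on $B_n\cap B_m$. Thus $u'$ is
regular.
\end{proof}

If an immersed disk has exactly two singular points, then the image of the chord
between them is a \emph{Delaunay edge}. Let $\Delta(x)$ be the union of the Delaunay
edges. By Lemma \ref{disk}, the closure of such a disk is a compact set which meets the
singularities only in the two endpoints of the chord. This persists, for a nearby disk,
under a small deformation of the charts. Therefore, up to isotopy,
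\begin{equation}\label{semi}
\Delta(x)\subset\Delta(x')\quad\text{for all $x'$ close to $x$.}
\end{equation}

\begin{proposition}\label{graph}
The set $\Delta(x)$ is a finite embedded graph whose vertices are the zeros, and whose
edges are essential and pairwise non-isotopic. Each component of $S-\Delta(x)$ is a disk
with at most one point of $P$, or an annulus disjoint from $P$ with admissible core curve.
\end{proposition}
\begin{proof}
Suppose that two edges cross. Place their disks $B,B'$ in the plane so that the chords
cross and the affine maps agree on $B\cap B'$. Then the endpoints of each chord lie outside
the closure of the other disk. The difference of the powers of a point with respect to the
two circles is an affine function. It is positive on one chord and negative on the other,
a contradiction. By the Gauss--Bonnet theorem, edges bound no monogon or bigon whose
interior misses $P$. So they are essential, pairwise non-isotopic and finite in number.

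If an immersed disk has at least three singular points, we call their convex hull a
\emph{polygon}. Tilting the disk shows that the sides of a polygon are Delaunay edges.
Its diagonals are not, by the argument with powers. So no edge enters a polygon, and its
boundary is a boundary cycle of the ribbon graph $\Delta(x)$.

Choose a side of an edge $e$, and move the disk of $e$ to this side through the pencil of
disks with the same chord. By Lemma \ref{disk}, we can continue until a further singular
point appears. Hence on this side $e$ bounds either a polygon or an immersed half-plane.
In the same way, for a direction $d$ at a zero $z$, enlarge a disk which has $z$ on its
boundary and inner normal $d$. Either we obtain an immersed half-plane, or an edge leaves
$z$ at an angle less than $\pi/2$ from $d$. If $z$ met no edge, we would get a nonconstant
holomorphic map $\C^*\to X-P$. This is impossible as $X-P$ is hyperbolic.

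Consider a boundary cycle which contains an edge with a half-plane. No edge enters this
half-plane, so the adjacent corners have angle at least $\pi$ and do not belong to polygons.
Thus all edges of the cycle have half-planes. Half-planes also exist for all directions in
a corner whose angle with both of its edges is at least $\pi/2$. The half-strips orthogonal
to the edges and the sectors formed by these directions fit together to an annulus $A$ with
a holomorphic map to $X-P$. There are three cases.

If all angles equal $\pi$ and the multiplier along the cycle is $1$, then $A$ is a
half-infinite Euclidean cylinder.

If the sectors have total angle $\Theta>0$, then far out and after rescaling, $A$ converges
to a sector of angle $\Theta$ whose sides are identified by a dilation. So $A$ contains
infinitely many disjoint essential annuli of modulus bounded from below. In this case and
in the first one, $A$ is conformally a punctured disk. Since $X-P$ is hyperbolic, the map
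$A\to X$ extends over the puncture. Hence the cycle is homotopically trivial or peripheral,
just as the cycle of a polygon is trivial. Pushed off $\Delta(x)$, such a cycle bounds a disk
with at most one point of $P$. As there are no monogons and no isolated vertices, this disk
is disjoint from $\Delta(x)$.

In the remaining case all angles equal $\pi$ and the multiplier is not $1$. Then the cycle
has winding number zero and is neither trivial nor peripheral. By (\ref{hopf}), a
complementary component bounded by such cycles is an annulus disjoint from $P$.
\end{proof}

\subsection{A tame map}

\begin{proposition}\label{tamemap}
There is a continuous $G$-equivariant map $\T\to\W$ with tame image.
\end{proposition}
\begin{proof}
Let $\mathcal D$ be the discrete set of all $\Gamma$-translates of the isotopy classes
$\Delta(x)$. It consists of finitely many $\Gamma$-orbits. For $\Delta\in\mathcal D$ let
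$\sigma(\Delta)$ be the multicurve of cores of complementary annuli. If
$\Delta\subset\Delta'$ then $\sigma(\Delta')\subset\sigma(\Delta)$. The stabilizer
$\Gamma_\Delta$ is torsion free and commensurable with the group of multitwists about
$\sigma(\Delta)$, so it has a compact classifying space. Hence there is a
$\Gamma_\Delta$-equivariant homotopy $R_\Delta^\tau:\T\to\T$, $\tau\in[0,1]$, from the identity
to a map with $\Gamma_\Delta$-bounded image. We choose these homotopies
$\Gamma$-equivariantly in $\Delta$.

The edges of $\Delta=\Delta(x)$ have constant direction, and the cone angles are fixed. So the
winding number of a curve which follows an edge path in $\Delta$ is bounded in terms of the
combinatorics of the path. Move $\Delta$ by some $f\in\Gamma$ to one of finitely many graphs.
Then $f\phi-\phi\in H^1(S,Q;\R)$ has bounded restriction to this graph. By duality, the kernel
of the restriction map is spanned by the cores of the annuli and by $V_\partial$. Consequently
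there are weights $c_\Delta$ with support in $\sigma(\Delta)$ such that the pairs
\begin{equation}\label{pairs}
(\Delta,\phi+[c_\Delta])\in\mathcal D\times\A
\end{equation}
form a $\Gamma$-bounded set. The group $G\cap\Gamma_\Delta$ virtually consists of twists about
admissible curves, so $\kappa$ vanishes on it. By Lemma \ref{orbits} it fixes $c_\Delta$. Thus
we may choose $c_\Delta$ to be $G$-equivariant in $\Delta$.

Using (\ref{semi}) and the Teichm\"uller metric, choose $G$-invariant radii $\epsilon(x)>0$ with
$\Delta(x)\subset\Delta(x')$ on the ball of radius $2\epsilon(x)$ about $x$. Let $U_\Delta$ be
the union of the open balls of radius $\epsilon(x)$ about the points with $\Delta(x)=\Delta$.
If $U_\Delta$ meets $U_{\Delta'}$, then one of the two graphs contains the other. Grouping the sets
$U_\Delta$ by the number of edges yields a finite invariant open cover of $\T$. From it we get an
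equivariant locally finite partition of unity $(\rho_\Delta)$ subordinate to $(U_\Delta)$.

For $x\in\T$ let $\Delta_0\subset\dots\subset\Delta_j$ be the graphs with $\rho_{\Delta_i}(x)>0$.
Put $\tau_i=\rho_{\Delta_i}(x)/\max_l\rho_{\Delta_l}(x)$ and
\[\xi(x)=R_{\Delta_0}^{\tau_0}\circ\dots\circ R_{\Delta_j}^{\tau_j}(x),
\qquad c(x)=\sum_i\rho_{\Delta_i}(x)c_{\Delta_i}.\]
The support of $c(x)$ lies in $\sigma(\Delta_0)$, and the map $(\xi,c):\T\to\W$ is continuous and
equivariant.

The pairs $(\Delta,R^1_\Delta y)$ form a $\Gamma$-bounded subset of $\mathcal D\times\T$. Boundedness
is preserved if we apply some $R_\Delta^\tau$ to the second entry or pass to a subgraph in the first.
Some $\tau_i$ equals one, and $j$ is bounded. So the pairs $(\Delta_0,\xi(x))$ form a $\Gamma$-bounded
set. By (\ref{pairs}), the same holds for the pairs $(\Delta_0,\phi+[c_{\Delta_i}])$. Their second
entries lie in $\A_{\sigma(\Delta_0)}$, on which $\Gamma_{\Delta_0}$ acts through a finite group.
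Therefore the triples $(\Delta_0,\xi(x),\phi+[c(x)])$ form a $\Gamma$-bounded set, which implies tameness.
\end{proof}

\section{Finiteness by induction over subsurfaces}\label{finite}

For framings without points of order zero, Theorem \ref{main1} follows from the next statement,
because $G/G^0$ is free abelian of finite rank.

\begin{theorem}\label{kernel}
If $\mu\geq 1$ then $G^0$ is of type $F_{\mu-1}$.
\end{theorem}

We use two criteria. The first is due to Brown \cite{Br87}. If $Y$ is an $(m-1)$-connected $H$-complex,
then $H$ is of type $F_m$ if and only if for every $H$-bounded set $K\subset Y$ there is an $H$-bounded
set in which all spheres in $K$ of dimension less than $m$ bound balls.

The second is due to Renz \cite{Re88}, see also \cite{BR88,BG03}. Let $G$ be of type $F_m$ with $m\geq 1$,
and let $Y_0$ be a cocompact $(m-1)$-connected $G$-complex of dimension $m$. Pull $h$ back to $Y_0$ by an
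equivariant map $Y_0\to\T$. Then $G^0$ is of type $F_m$ if every non-zero character of $G$ which vanishes
on $G^0$ belongs to the invariant $\Sigma^m(G)$. Explicitly, the condition is that for each non-zero linear
form $t$ on $V_\partial$ there is a number $C$ such that all spheres of dimension less than $m$ in
$\{t\circ h\leq 0\}$ bound balls in $\{t\circ h\leq C\}$.

\subsection{Removing weights}

The induction hypothesis enters through the following lemma.

\begin{lemma}\label{descent}
Let $G^0$ be of type $F_m$, $m\geq 0$. Let $Y\subset\T$ be a cocompact $G$-subcomplex of dimension at most $m$
and let $\epsilon\in\{\pm1\}^Q$. Then there are an equivariant map $H:Y\times[0,\infty)\to\T$ with $G$-bounded
image and an invariant map $s:Y\times[0,\infty)\to\R^Q$ such that
\begin{enumerate}
\item $H(y,0)=y$ and $s(y,0)=0$,
\item $h(H(y,\tau))-h(y)-[s(y,\tau)]$ is bounded,
\item each function $\tau\mapsto\epsilon_qs_q(y,\tau)$ increases strictly to infinity.
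\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ is of type $F_m$. Choose $Y_0$ as above, with $Y_0=G$ if $m=0$, and equivariant maps $j:Y\to Y_0$
and $\iota:Y_0\to\T$. Preimages of balls under $h:Y_0\to V_\partial$ are $G^0$-bounded, and $\kappa(G)$ is a
lattice. So by Brown's criterion, a sphere of dimension less than $m$ over a ball of radius $R$ can be filled
over the concentric ball of a radius which only depends on $R$.

For any $L>0$ we can therefore construct, by induction over the skeleta, an equivariant map $\Psi:Y_0\to Y_0$
such that $w=h\Psi-h-L[\epsilon]$ is bounded independently of $L$. Fix $L$ so large that the invariant function
$a=L\epsilon+\tilde w:Y_0\to\R^Q$ satisfies $\epsilon_qa_q\geq 1$ for all $q$.

On $[0,1]$ let $H$ be an equivariant homotopy from the inclusion to $\iota\Psi j$. On $[n,n+1]$, $n\geq 1$,
let it be a fixed equivariant homotopy from $\iota$ to $\iota\Psi$, precomposed with $\Psi^nj$. Put
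$s(y,n)=\sum_{0\leq l<n}a(\Psi^ljy)$ and interpolate linearly.
\end{proof}

For $t\in\R^Q$ and a weight $c$ write $t(c)=\sum_qt_qc_q$. The next proposition uses (\ref{additive}) in the manner
of Meinert's inequality for the $\Sigma$-invariants of direct products. At each point only one of the pieces has
to move.

\begin{proposition}\label{remove}
Assume that Theorem \ref{kernel} holds for the pieces of all non-empty admissible multicurves. Let $t\in\R^Q$
and let $\K\subset\W$ be tame. Then there is a tame set $\K'$ with the following property. Every equivariant map
$(x,c):Y\to\W$ with image in $\K$, where $Y$ is a $G$-complex of dimension less than $\mu$, is equivariantly
homotopic in $\K'$ to a map with empty support. Along the homotopy, $t(c)$ and all $|c_\gamma|$ are non-increasing.
\end{proposition}
\begin{proof}
Suppose that all supports consist of at most $k\geq 1$ curves. It suffices to reduce this bound to $k-1$ within a
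tame set which does not depend on $Y$ or on the map. Let $\sigma$ be an oriented admissible multicurve with $k$
curves. Let $W\subset Y$ be the open set on which $c_\gamma>0$ for all $\gamma\in\sigma$. The sets $W$ for distinct
$\sigma$ are disjoint. By Lemma \ref{orbits}, we only have to treat finitely many $\sigma$, provided that the
construction is equivariant for $G_\sigma=G\cap\Gamma_\sigma$. This group maps into $\prod_vG_v$.

{\sl Step 1: General position.}
On $W$ the points $(x,\phi+[c])$ form a $\Gamma_\sigma$-bounded set. Apply to $x$ a fixed $\Gamma_\sigma$-equivariant
deformation of $\T$ into $E_\sigma$. This preserves tameness. By Lemma \ref{tame}, each $x_v$ now has values in a
cocompact $G_v$-subcomplex $C_v\subset\T_v$ which only depends on $\K$. Let $Y_v$ be the $(\mu_v-1)$-skeleton of $C_v$.
It is empty if $\mu_v\leq 0$.

Triangulate $W$ finely. Cellular approximation moves $(x_v)_v$ by a bounded amount into the $(\mu-1)$-skeleton of
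$\prod_vC_v$. By (\ref{additive}), each point of this skeleton has a coordinate in some $Y_v$. Next apply a fixed
equivariant deformation of each $C_v$ which moves a neighborhood of $Y_v$ into $Y_v$. Then the interiors of the sets
$x_v^{-1}(Y_v)$ cover $W$. Let $(\rho_v)$ be a subordinate $G_\sigma$-invariant partition of unity. These homotopies
lift equivariantly to $E_\sigma$, by the homotopy lifting property of the torus bundle. We leave $c$ unchanged, and
Lemma \ref{tame} shows that we stay in a tame set.

{\sl Step 2: Decreasing the weights.}
For $q\in Q_v$, the curve $\partial_q$ of the piece is either a peripheral curve of $S-Q$ or a curve of $\sigma$ with
one of its two orientations. So we may view vectors in $\R^{Q_v}$ as weights on $S$. Choose signs $\epsilon_q$ such that
adding $\epsilon_q\partial_q$ does not increase $t(c)$ in the first case, and decreases the coefficient of the curve of
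$\sigma$ in the second. Let $H_v,s_v$ be given by Lemma \ref{descent} for $Y_v$ and these signs. For $y\in W$ put
\begin{align*}
x_v(y,\tau)&=H_v(x_v(y),\rho_v(y)\tau),\\
c(y,\tau)&=c(y)+\sum_vs_v(x_v(y),\rho_v(y)\tau).
\end{align*}
Pieces with $\rho_v(y)=0$ do not move and do not contribute to the sum. Lift this homotopy to $E_\sigma$. It is tame by
Lemma \ref{descent} and Lemma \ref{tame}.

Each function $\tau\mapsto c_\gamma(y,\tau)$, $\gamma\in\sigma$, starts at a positive value and either is constant or
decreases strictly to $-\infty$. The latter holds for at least one $\gamma$, since each piece is adjacent to $\sigma$.
So the first time $\tau(y)$ at which one of these functions vanishes is finite and continuous in $y$. We stop at this time.

{\sl Step 3: Cutting off.}
Parametrize the concatenation of the two homotopies by $[0,1]$. Let $m(y)$ be the smallest initial coefficient
$c_\gamma(y)$, $\gamma\in\sigma$. At $y$, run the homotopy only up to the time $\max(0,\min(1,m(y)-1))$. It is then constant
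near the frontier of $W$, and we extend it by the constant homotopy to the complement of the sets $W$. At the end, every weight
whose support has $k$ curves has a coefficient $c_\gamma$ with $0<|c_\gamma|\leq 2$. Finally shrink all $|c_\gamma|$, at all points
of $Y$, to $\max(0,|c_\gamma|-2)$. This preserves tameness because the curves of the support have bounded length. Now all supports
have at most $k-1$ curves.
\end{proof}

\subsection{Level sets of harmonic functions}

Let $t\in\R^Q$ be non-zero with $\sum_qt_q=0$. These vectors are precisely the non-zero linear forms on $V_\partial$.

\begin{proposition}\label{spread}
Let $Y$ be a cocompact $G$-complex of dimension less than $\mu$. Then there are an equivariant map $\iota:Y\to\T$, a number
$\delta>0$ and equivariant maps $(x_L,c_L):Y\to\W$ for $L>0$, with images in one tame set, such that
\[t(c_L(y))\leq t(h(\iota y))-\delta L\quad\text{for all }y\in Y.\]
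\end{proposition}
\begin{proof}
Let $Q'=\{q\mid t_q\neq 0\}$. For $x\in\T$ let $u$ be a harmonic function on $X-Q'$ with singularity $t_q\log|\zeta|$ at
$q\in Q'$. The form $\eta=2\partial u$ has simple poles at $Q'$ with residues $t_q$. Call the zeros of $\eta$ and the points of
$P-Q'$ \emph{special}. Their number $n$ satisfies $1\leq n\leq 2g-2+|P|$. Normalize $u$ so that its smallest value at a special
point is zero.

Let $\mathcal E\subset\T$ be the locus where $u$ vanishes at all special points. On a stratum of meromorphic differentials with
marked points, the periods relative to the special points are local coordinates (see \cite{Bo15}). Apart from the residues there
are $2g+n-1$ of them, and over $\mathcal E$ they are purely imaginary. So $\mathcal E$ is covered by countably many smooth images
of manifolds of real dimension at most $4g-3+|P|$. Their codimension in $\T$ is at least $2g-3+|P|$. This is at least $\mu$ because
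$P$ contains a zero. By general position in $\T/G$, there is an equivariant map $\iota:Y\to\T-\mathcal E$.

For $\lambda>0$ let $U_\lambda\subset\T$ be the open invariant set on which $\lambda$ is smaller than the largest special value
of $u$ and is not itself a special value. These sets cover $\T-\mathcal E$. On $U_\lambda$ define
\[d_\lambda=\partial\{u<\lambda\}-\sum_{q\in Q,\ u(q)<\lambda}\partial_q.\]
By the maximum principle, a disk bounded by a level curve contains a point of $Q'$. So $d_\lambda$ is a weight. It is locally
constant on $U_\lambda$, and $[d_\lambda]=0$.

We claim that $t(d_\lambda)<0$. The flux $\frac1{2\pi}\int *du$ vanishes on $d_\lambda$, equals $t_q$ on $\partial_q$, and is positive
on each component of $\partial\{u<\lambda\}$. Hence $-t(d_\lambda)$ is the total flux of the non-peripheral components, and we have to
see that there is one. A peripheral component bounds a disk containing one pole of $\eta$. By the Poincar\'e--Hopf theorem this disk
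contains no special point, and so it contains no other component of the level set. If all components were peripheral, the complement
of these disks would be connected and contain all special points. These would then lie on one side of the level $\lambda$, contrary to
the definition of $U_\lambda$.

Average finitely many $d_\lambda$ with an invariant partition of unity on $Y$. Distinct level sets are disjoint, so we obtain weights
$d(y)$, continuous in $y$, with $d(fy)=f_*d(y)$, $[d(y)]=0$ and $t(d(y))\leq-\delta<0$. By cocompactness, the length of $\supp d(y)$ at
$\iota y$ is bounded. Write $d=d'+d''$, where $d''$ collects the terms $d_\gamma\gamma$ with $\phi(\gamma)\neq 0$. Put
\[c_L(y)=\widetilde{h(\iota y)}+Ld'(y).\]
Let $x_L(y)$ be obtained from $\iota y$ by Fenchel--Nielsen twists of $-Ld_\gamma(y)/\phi(\gamma)$ full turns about the curves $\gamma$ of
$\supp d''(y)$. The required inequality holds, and
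\[\phi+[c_L(y)]=\phi+h(\iota y)-L[d''(y)].\]
Let $T$ be the multitwist given by the integer parts of the twist parameters. By (\ref{twist}), the point $T^{-1}(x_L(y),\phi+[c_L(y)])$
arises from $(\iota y,\phi+h(\iota y))$ by twisting less than once about curves of bounded length and adding bounded multiples of their
classes. This proves tameness, uniformly in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We use induction on $3g-3+|P|$. This number is smaller for the pieces of a non-empty multicurve, so Proposition \ref{remove} is available.
Let $m=\mu-1$. We may assume that $m\geq 1$.

Apply Proposition \ref{remove} to the restriction of the map from Proposition \ref{tamemap} to the $m$-skeleton $\T^{(m)}$ of an invariant
triangulation. By Lemma \ref{tame}, we obtain an equivariant map $F:\T^{(m)}\to\T$ with $G$-bounded image. Let $K\subset\T$ be a cocompact
subcomplex. A sphere in $K$ of dimension less than $m$ can be moved into $K\cap\T^{(m)}$, and it bounds a ball in $\T^{(m)}$. The image of
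this ball under $F$, together with a fixed equivariant homotopy from the inclusion to $F$, fills the sphere in a $G$-bounded set which only
depends on $K$. By Brown's criterion, $G$ is of type $F_m$.

Let $Y_0$ be as in the criterion of Renz and let $t\neq 0$ be a linear form on $V_\partial$. Apply Proposition \ref{spread} to $Y_0$, followed
by Proposition \ref{remove} and Lemma \ref{tame}. This yields equivariant maps $F_L$ from $Y_0$ to a cocompact subcomplex $K\subset\T$ with
\[t\circ h\circ F_L\leq t\circ h-\delta L+C,\]
where $K$ and $C$ do not depend on $L$. Move $F_L$ by a bounded amount into $K^{(m)}$ and compose with a fixed equivariant map $K^{(m)}\to Y_0$.
This changes $h$ by an amount bounded independently of $L$. For large $L$ we thus get an equivariant map $\Psi:Y_0\to Y_0$ with
$t\circ h\circ\Psi\leq t\circ h-1$, which we may take to be cellular.

On the $(m-1)$-skeleton, $\Psi$ is equivariantly homotopic in $Y_0$ to the inclusion. Iterating this homotopy connects a cellular sphere of
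dimension less than $m$ to its image under $\Psi^n$, and it raises $t\circ h$ by at most a constant independent of $n$. If the sphere bounds a
ball $e$, then $t\circ h\leq 0$ on $\Psi^ne$ for large $n$. The criterion of Renz now shows that $G^0$ is of type $F_m$.
\end{proof}

\section{Homology in degree $2g-2$}\label{infinite}

We turn to Theorem \ref{main2}. Let $g\geq 2$, let all points of $P$ be zeros and write $N=\mu=2g-2$. Now $Q=\emptyset$ and $V=H_1(S,\R)$.
Denote by $\Lambda\subset V$ the integral lattice and by $\|\cdot\|_x$ the Hodge norm.

\subsection{Cohomology classes from canonical divisors}

For $x\in\T$ let $b(x)\in\A$ be given by the winding numbers of the one-form with divisor $D$ and unitary multipliers from Section \ref{delaunay}.
The map $b$ is $\Mod(S,P)$-equivariant. By Lemma \ref{tame}, a subset of $\T$ is $G$-bounded if and only if it is $\Gamma$-bounded and
$\|b(x)-\phi\|_x$ is bounded on it.

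Modulo $\Lambda$, the class $\beta=b(x)-\phi$ is Poincar\'e dual to the character of the multipliers. So by Abel's theorem, for any canonical
divisor $K$ we have
\begin{equation}\label{abel}
\int_\beta\eta=\pm\int_K^D\eta\quad\text{for all holomorphic one-forms }\eta.
\end{equation}
The sign is universal, and the right hand side is taken along a suitable one-chain with boundary $D-K$.

Let $\mathcal S$ be the space of triples $(X,D,\beta)$ satisfying (\ref{abel}), where $X$ is a marked closed Riemann surface, $D$ is any effective
divisor of degree $N$ and $\beta\in V$. It covers the bundle of $N$-th symmetric products over the Teichm\"uller space of $S$, so it is a complex
manifold. We have a $\Mod(S,P)[\phi]$-equivariant map
\[J_\phi:\T\to\mathcal S,\qquad J_\phi(x)=(X,D,b(x)-\phi).\]
For $w\in\Lambda$ the set $\{\beta=w\}$ is a copy of the bundle of canonical linear systems. It is a closed complex submanifold of real
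codimension $N$. For an integer $r\geq 1$ put
\[Z_r=\{\beta\in r\Lambda-\{0\}\}\subset\mathcal S.\]
This submanifold is invariant under the mapping class group. On a $\Gamma$-bounded set, the Hodge norms of non-zero integral classes are bounded
from below. Hence the image under $J_\phi$ of a $G$-bounded set misses $Z_r$ for all large $r$.

\begin{proposition}\label{balls}
There is a cocompact $G$-subcomplex $C_0\subset\T$ with the following property. For infinitely many $r$, there is a map $e_r$ from an $N$-ball to
$\T$ with boundary in $C_0$ such that $J_\phi e_r$ has intersection number $\pm 1$ with $Z_r$.
\end{proposition}

This implies Theorem \ref{main2}. Namely, for large $r$ the equivariant Thom class of $Z_r$ pulls back to a class
$\theta_r\in H^N(\T/G,C_0/G;\Q)$ with $\theta_r(e_r)=\pm1$. Choose $r_1<r_2<\cdots$ so that $J_\phi e_{r_i}$ misses $Z_{r_j}$ for $j>i$.
Then the classes $\theta_{r_j}$ are linearly independent. As $C_0/G$ is a finite complex, their images span an infinite dimensional subspace of
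$H^N(G,\Q)$. By equivariance, these images are restrictions of classes in $H^N(\Mod(S,P)[\phi],\Q)$.

\subsection{A single zero}

We first prove Proposition \ref{balls} for $|P|=1$. Let $\omega_0$ be an abelian differential with one zero and one horizontal cylinder, of
circumference one and with core curve $\gamma$. For instance, divide both boundary circles of a cylinder into $2g-1$ equal intervals and glue them
in reversed order. Let $\phi_0$ be the horizontal framing of $\omega_0$ and put
\[\phi_r=\phi_0-r[\gamma].\]
As $\phi_0(\gamma)=0$, the Arf invariant of $\phi_r$ alternates with $r$. This invariant classifies the orbits of framings for $|P|=1$
(Theorem 2.9 of \cite{RW14}). We only consider those $r$ for which some mapping class takes $\phi_r$ to $\phi$. We construct $e_r$ for $\phi_r$
and transport it by this mapping class. This preserves $Z_r$ and the bounds in the definition of tameness.

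{\sl Step 1: A small transverse ball.}
Write $\omega_0=\zeta^Nd\zeta$ on a small disk about the zero. For small $a\in\C^N$ put
\[p_a=\zeta^N+\sum_{j=0}^{N-1}a_j\zeta^j,\qquad W_a(\zeta)=\int_0^\zeta p_a\,d\zeta.\]
Cut out the disk and glue it back along an annulus, by the holomorphic map close to the identity which matches $W_a$ with $W_0$. This is the familiar
breaking up of a zero (compare \cite{KZ03}). It gives a holomorphic family of abelian differentials $(X_a,\omega_a)$ with constant periods and with
$\omega_a=p_a\,d\zeta$ on the disk. Marking the point $\zeta=0$ defines $x(a)\in\T$.

The map $a\mapsto J_{\phi_r}(x(a))$ is transverse to $Z_r$ at $0$. To see this, compare it with the map
$a\mapsto(X_a,{\rm div}\,\omega_a,r[\gamma])$ into $Z_r$. The coefficients of a monic polynomial in $\zeta$ are coordinates on the symmetric product,
and the two maps are given by $\zeta^N$ and $p_a$. So the difference of their differentials maps onto the tangent space of the symmetric product, and
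hence onto the normal space of $Z_r$. It follows that near $0$, the set
\[M=\{a\mid b(x(a))=\phi_0\}\]
is a complex submanifold of real dimension $N$.

For a holomorphic one-form $\omega$ on the surface $x$, put
\[\Phi(x,\omega)=\int_{b(x)-\phi_0}\omega.\]
Let $y_1,\dots,y_N$ be the roots of $p_a$. By (\ref{abel}) and continuity, $\Phi(x(a),\omega_a)=\pm I(a)$ with $I(a)=-\sum_iW_a(y_i)$.
Since $W_a'(y_i)=0$, Newton's identities give
\[\frac{\partial I}{\partial a_j}=-\frac1{j+1}\sum_iy_i^{j+1}=a_{N-1-j}+O(|a|^2).\]
Thus $I$ has a non-degenerate critical point at $0$. Choose a real $N$-dimensional subspace of $\C^N$ on which the Hessian of ${\rm Re}\,\Phi$ is
negative definite, and a small ball $e$ about $0$ in this subspace. As $\Phi$ vanishes on $M$, the ball $e$ meets $M$ only at $0$, and transversely.

The map from $a$ to the unordered tuple of critical values $W_a(y_i)$ is weighted homogeneous. If all critical values vanish, then $W_a$ has only one
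root, and so $a=0$. Hence this map is finite, and the set of $a$ with only real critical values has real dimension at most $N$. We perturb $e$ near
its boundary sphere $Y$, within $\{{\rm Re}\,\Phi<0\}$, so that $Y$ avoids this set.

{\sl Step 2: Twisting.}
For $a\in Y$, the function $u={\rm Im}\int_0\omega_a$ is single valued on $X_a-\gamma$. Its values at the marked point and at the zeros of $\omega_a$
are not all equal. Let $\lambda$ be different from these values and lie between the smallest and the largest. Then $u^{-1}(\lambda)$ is a union of
closed horizontal geodesics whose sum is homologous to $\gamma$. None of them is isotopic to $\gamma$ in $S-P$. Otherwise it would have length one and
be the whole level set, and one of the two sides of the level set would be an annulus without zeros or marked point.

As in the proof of Proposition \ref{spread}, a partition of unity on $Y$ combines such level sets to continuous weights
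\[d(a)=\sum_\delta d_\delta(a)\delta,\qquad d_\delta\geq 0,\qquad[d(a)]=[\gamma].\]
Here each $\delta$ is disjoint from $\gamma$, distinct from $\gamma$ and oriented so that $\ell_\delta=\int_\delta\omega_a>0$. Write $d=d'+d''$,
where $d''$ collects the terms with $\phi_0(\delta)=\phi_r(\delta)\neq 0$.

For $\tau\geq 0$, cut the translation surface along the geodesics $\delta$ of $\supp d''(a)$ and reglue with a shift of
$-\tau d_\delta(a)/\phi_0(\delta)$ full turns. Call the result $(x_\tau(a),\omega_\tau(a))$ and put
\[c_\tau(a)=(r-\tau)\gamma+\tau d'(a),\quad\text{so that}\quad\phi_r+[c_\tau(a)]=\phi_0-\tau[d''(a)].\]
A full turn is the Dehn twist $T_\delta$. By (\ref{twist}) and compactness of $Y$, the pairs $(x_\tau(a),c_\tau(a))$ are tame for $\phi_r$, uniformly
in $a$, $\tau$ and $r$. After transport to $\phi$ they lie in one tame set $\K$.

By (\ref{abel}), along this deformation $\Phi$ is, up to sign, the period of a fixed relative homology class. So it is an affine function of the shifts.
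A full turn about $\delta$ changes it by
\[\int_{\phi_0-T_\delta^{-1}\phi_0}\omega_a=\phi_0(\delta)\ell_\delta.\]
Consequently
\[{\rm Re}\,\Phi(x_\tau(a),\omega_\tau(a))={\rm Re}\,\Phi(x(a),\omega_a)-\tau\sum_{\phi_0(\delta)\neq0}d_\delta(a)\ell_\delta<0.\]
In particular, $b(x_\tau(a))\neq\phi_0$.

For a number $L$ to be chosen below, attach the homotopy $(x_\tau)_{0\leq\tau\leq L}$ to $e$. On the resulting ball, $b-\phi_0$ ranges in a compact set
independent of $r$, and it vanishes only at the center. So for $r$ large compared with $L$, the image of this ball under $J_{\phi_r}$ meets $Z_r$
exactly once, and transversely.

{\sl Step 3: Returning to a bounded set.}
Transport $(x_L,c_L)$ to $\phi$, extend it equivariantly to $G\times Y$, and apply Proposition \ref{remove}. This is possible since $\dim Y=\mu-1$.
We obtain a homotopy in a tame set $\K'$ which is independent of $L$ and $r$. By Lemma \ref{tame}, it ends in a cocompact subcomplex $C_0$ which is
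independent of $L$ and $r$ as well. Attaching this homotopy defines $e_r$. It remains to show that it avoids $Z_r$.

For $(x,c)\in\K'$ the norm $\|b(x)-\phi-[c]\|_x$ is bounded. As every piece contains a zero, $\supp c$ is nonseparating. Since the pairs $(x,\supp c)$
form a $\Gamma$-bounded set, there are integral classes of bounded norm which are dual to the curves of $\supp c$ for the intersection form. Hence there
is a constant $C$, only depending on $\K'$, such that whenever $b(x)-\phi\in r\Lambda$, every coefficient of $c$ lies within $C$ of $r\Z$.

Fix $L>C$. For large $r$, all coefficients of $c_L$ have absolute value at most $r-L$, and this remains true along the homotopy. So if
$b(x)-\phi\in r\Lambda$ at some point of the homotopy, then all coefficients of $c$ have absolute value at most $C$. But then $\|b(x)-\phi\|_x$ is bounded
independently of $r$, which for large $r$ forces $b(x)-\phi=0$. Thus the homotopy avoids $Z_r$, and Proposition \ref{balls} holds for $|P|=1$.

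\subsection{Several zeros}

Let $P=\{z_1,\dots,z_n\}$ with orders $k_1,\dots,k_n$, and let $\T_1$ be the Teichm\"uller space of $S$ with one marked point $z$. As $\T_1$ is contractible,
we can choose continuously a unit tangent vector $\xi$ at $z$ for the hyperbolic metric on the closed surface $X$. Put
\[z_j(\tau)=\exp_z\Bigl(\frac{\tau j}{n+1}\,{\rm inj}(X)\,\xi\Bigr)\qquad(0\leq\tau\leq 1).\]
The points $z_j(1)$ are distinct, and this family of configurations lifts to a map $\varsigma:\T_1\to\T$. The divisors $\sum_jk_jz_j(\tau)$ lift to a homotopy
from $J_\phi\varsigma$ to a map $\T_1\to\mathcal S$ with divisor $Nz$. Two such maps differ by a constant element of $\Lambda$. So this map equals $J_{\phi'}$
for a framing $\phi'$ of $S-\{z\}$.

Let $C_0'$ and $e_r'$ be given by the case of one zero, for $\phi'$. Over $C_0'$ the surfaces $X$ lie in a compact part of moduli space, and the points $z_j(1)$
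are uniformly separated. By (\ref{abel}), the Hodge norm of $\beta$ stays bounded during the homotopy. Therefore $\varsigma(C_0')$ is $G$-bounded, and for large $r$
the homotopy restricted to $C_0'$ misses $Z_r$. The balls $e_r=\varsigma e_r'$ thus have intersection number $\pm1$ with $Z_r$. This finishes the proof of
Proposition \ref{balls}. \qed

\appendix
\section{Points of order zero and surfaces with boundary}

We extend Theorems \ref{main1} and \ref{main2} to the remaining cases. Let
\[1\to K\to H\to H'\to 1\]
be exact, where $K$ has a finite classifying space. If $H'$ is of type $F_m$ then so is $H$. If in addition $H_{m+1}(H',\Q)$ is infinite dimensional, then so is
$H_{m+1}(H,\Q)$. Indeed, in the Lyndon--Hochschild--Serre spectral sequence the differentials leaving $H_{m+1}(H',\Q)$ have finite dimensional targets. Both properties
also pass to subgroups of finite index.

Let $p\in P$ have order zero. Framings of $S-P$ with order zero at $p$ correspond bijectively to framings of the surface in which $p$ is filled in. By the Birman exact
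sequence \cite{FM12}, forgetting $p$ defines a surjection of framed mapping class groups whose kernel is free of finite rank. The same holds for the groups $G^0$.
This proves both theorems, and Theorem \ref{kernel} for $g\geq 2$, for arbitrary orders.

Finally, let $\Sigma$ be a compact surface of genus $g\geq 2$ with non-empty boundary. Let $\Mod(\Sigma)[\phi]$ be the stabilizer of a framing up to homotopy relative to
$\partial\Sigma$. Cap the boundary with marked disks to obtain $(S,P)$, and let $G'<\Mod(\Sigma)$ be the preimage of $G^0$. The map $f\mapsto f\phi-\phi$ is a homomorphism
from $G'$ to the subgroup of $H_1(\Sigma,\Z)$ spanned by the boundary classes $[\partial_p]$, $p\notin Q$. Its kernel has finite index in $\Mod(\Sigma)[\phi]$. By twist
linearity, the twist about $\partial_p$ is mapped to $\pm(k_p+1)[\partial_p]$, and $k_p+1\neq 0$ for $p\notin Q$. So the kernel and the boundary twists together generate a
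subgroup of finite index of $G'$. Hence the kernel is an extension of a subgroup of finite index of $G^0$ by a free abelian group of finite rank, and Theorem \ref{main1}
follows for $\Mod(\Sigma)[\phi]$. If there are no poles, then $\Mod(\Sigma)[\phi]$ itself is such an extension of a subgroup of finite index of $\Mod(S,P)[\phi]$, which
gives Theorem \ref{main2}.

\end{document}
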